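\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Lin}{\mathcal L}
\newcommand{\ah}{\hat\alpha}
\newcommand{\ii}{\sqrt{-1}}

\title[The sharp Ricci pinching constant]{Vanishing and existence results on the sharp Ricci pinching constant of complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact constant in the four-dimensional Ricci pinching problem: the condition $\Ric\ge\eps Sg\ge0$ forces a complete four-manifold to be compact or Ricci-flat if and only if $\eps\ge\frac16$. In every dimension $n\ge4$, the exact constant for manifolds of at most quartic volume growth is $\frac1{2(n-1)}$. With no growth assumption, the same conclusion follows from $S\ge0$ and $|\Ric|^2\le\kappa S^2$ when $\kappa<\frac1{n-1}$, and this range is sharp too.
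\end{abstract}

\maketitle

\section*{Introduction}

A conjecture of Hamilton \cite[Conjecture 3.39]{CLN} asks for a scale invariant form of the Bonnet--Myers theorem. Let $(M^n,g)$ be connected and complete, with scalar curvature $S$. It is called Ricci-pinched if
\begin{equation}\label{e:pinch}
\Ric\ge\eps Sg\ge0
\end{equation}
for some $\eps>0$. After work of Chen--Zhu \cite{CZ}, Lott \cite{Lo} and Deruelle--Schulze--Simon \cite{DSS1}, Lee--Topping \cite{LT} completed the proof of the following.

\begin{thm}(Lott, Deruelle--Schulze--Simon, Lee--Topping)
A complete Ricci-pinched three-manifold is compact or flat.
\end{thm}

For $n\ge4$ one has to allow Ricci-flat manifolds. Ni conjectured that these are the only noncompact Ricci-pinched ones (see \cite[Conjecture 1.1]{DJ}), and the question is also raised in \cite{DSS2}. Deruelle--Lee--Schulze--Simon--Topping \cite{DLSST} proved that PIC1-pinched manifolds are compact or flat. In the K\"ahler case there are results of Liu--Ni \cite{LN} and the following theorem \cite{DJ}.

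\begin{thm}(Deng--Ji)
A complete Ricci-pinched K\"ahler manifold of complex dimension at least two is compact or Ricci-flat.
\end{thm}

These results use either the full curvature tensor or a complex structure. We ask for which $\eps$ the condition \eqref{e:pinch} is enough on its own. In dimension four we give the complete answer, including the endpoint.

\begin{theorem}\label{thm:four}
Let $\eps>0$. Every complete four-manifold satisfying \eqref{e:pinch} is compact or Ricci-flat if and only if $\eps\ge\frac16$.
\end{theorem}

The volume $V(R)$ of the ball $B(p,R)$ in such a manifold is $O(R^4)$. So Theorem \ref{thm:four} is the case $n=4$ of the next two theorems.

\begin{theorem}\label{thm:quartic}
Let $M^n$, $n\ge4$, be complete, noncompact and Ricci-pinched, with
\begin{equation}\label{e:q}
|\Ric|^2\le\frac n{4(n-1)}\,S^2 .
\end{equation}
If $\liminf_{R\to\infty}R^{-4}V(R)<\infty$, then $M$ is Ricci-flat. Condition \eqref{e:q} holds automatically when \eqref{e:pinch} holds with $\eps\ge\frac1{2(n-1)}$.
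\end{theorem}

\begin{theorem}\label{thm:example}
For every $n\ge4$ and $0<\eps<\frac1{2(n-1)}$ there is a complete noncompact manifold $M^n$ with $\Ric>\eps Sg>0$, bounded curvature and quadratic volume growth.
\end{theorem}

Thus the conjecture holds only in a restricted range of $\eps$, and for at most quartic growth that range is now known exactly. For arbitrary growth we prove a theorem that is sharp for the norm of the Ricci tensor.

\begin{theorem}\label{thm:norm}
Let $M^n$, $n\ge4$, be complete and noncompact. If $S\ge0$ and $|\Ric|^2\le\kappa S^2$ for a constant $\kappa<\frac1{n-1}$, then $M$ is Ricci-flat. This applies in particular when \eqref{e:pinch} holds with $\eps>\frac{n-2}{n(n-1)}$.
\end{theorem}

The cylinder $\mathbb R\times S^{n-1}$ has $|\Ric|^2=\frac{S^2}{n-1}$, so the range of $\kappa$ cannot be enlarged. For $n\ge5$ and faster than quartic growth, we do not decide the range $\frac1{2(n-1)}\le\eps\le\frac{n-2}{n(n-1)}$.

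Our approach to vanishing comes from the work of Li--Wang \cite{LW} on weighted Poincar\'e inequalities, as applied to harmonic forms by Lam \cite{Lam}.

\begin{thm}(Lam)
Suppose that a complete manifold $M^n$ satisfies $\int\rho\phi^2\le\int|\nabla\phi|^2$ for all $\phi\in C_c^\infty(M)$, where $0\le\rho=O(r^{2-\alpha})$ and $0<\alpha<2$. If $\Ric\ge-\frac n{n-1}\rho+\delta$ for some $\delta>0$, then every $L^2$ harmonic $1$-form vanishes.
\end{thm}

There the Poincar\'e inequality absorbs the bad term of the Bochner formula, the refined Kato inequality fixes the constant, and a growth condition removes the cutoff error. We run this argument for $dv$, where $v$ is a potential for the scalar curvature. In Theorem \ref{thm:quartic} the growth condition alone disposes of the error. In Theorem \ref{thm:norm} we insert a power of a Green's function, and absorb the new terms with the Poincar\'e inequality that this function generates.

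The link between $S$ and $\Hess v$ is the Bianchi identity. It was used in this way on closed manifolds in the almost-Schur lemma of De Lellis--Topping \cite{DT}; see Ge--Wang \cite{GW} for its form in terms of the Schouten tensor. Euclidean Hessian estimates with power weights go back to Cordes \cite{Co}. The examples are built from the periodic Schwarzschild metrics of Myers \cite{My} and Korotkin--Nicolai \cite{KN}. Killing circle factors by surgery to obtain positive Ricci curvature is an idea of Sha--Yang \cite{SY} and Anderson \cite{An}.

\section*{Some lemmas}

Put
$$A=\Ric-\frac{S}{2(n-1)}\,g,\qquad \sigma=\tr A=\frac{n-2}{2(n-1)}\,S,\qquad q=\sigma^2-|A|^2 .$$
A direct computation gives $q=\frac n{4(n-1)}S^2-|\Ric|^2$. So \eqref{e:q} says that $q\ge0$, which is clear when $A\ge0$. The Bianchi identity reads $\dv A=d\sigma$.

In this section and the next, $M$ is complete and noncompact with $\Ric\ge0$. We write $\avg_B$ for the mean value over $B$. We use the Bishop--Gromov inequality freely, together with three standard facts on a ball $B=B(x,r)$.
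\begin{enumerate}
\item[(a)] For Lipschitz $f$ we have $(\avg_B|f|^{\frac n{n-1}})^{\frac{n-1}n}\le C\avg_B(r|\nabla f|+|f|)$; see \cite{MS}.
\item[(b)] If $h$ is harmonic on $B$, then $|h(x)|\le C\avg_B|h|$; see \cite{LS}.
\item[(c)] If $v\in H_0^1(B)$ and $\Delta v=F$ with $F\ge0$ bounded, then $v\le0$ and $\int_B|v|\le Cr^2\int_BF$.
\end{enumerate}
For (c), let $d$ be the distance from a point at distance $2r$ from $x$. Then $\Delta d^{-n}\ge2nd^{-n-2}$ weakly on $B$. By comparison, the solution $\tau\in H^1_0(B)$ of $\Delta\tau=-1$ is at most $Cr^2$. Finally $\int|v|=\int\tau F$.

For a local solution of $\Delta v=\sigma$ we set
$$N=\Hess v-A,\qquad \E(v)=|N|^2+q+\sigma|\nabla v|^2 .$$

\begin{lem}\label{lem:bochner}
Assume \eqref{e:pinch} and $q\ge0$. Let $\Delta v=\sigma$ on an open set, let $\phi\ge0$ be Lipschitz with compact support in that set, and let $\eta>0$. Then, with $C=C(n,\eps)$,
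\begin{gather}
\int\phi^2\E(v)\le C\int|\nabla\phi|^2\bigl(|\nabla v|^2+\sigma\bigr),\label{e:cacc}\\
\int\phi\sigma\le2\eta\int|\nabla\phi|+2\int_{\{\eta<|\nabla v|<2\eta\}}\phi|N|+3\int_{\{|\nabla v|>\eta\}}\phi\sigma.\label{e:mass}
\end{gather}
\end{lem}

\begin{proof}
Write $H=\Hess v$. The Bochner formula and the Bianchi identity give
\begin{align*}
\dv(H\nabla v)&=|H|^2+\la\nabla\sigma,\nabla v\ra+\Ric(\nabla v,\nabla v),\\
\dv(A\nabla v)&=\la A,H\ra+\la\nabla\sigma,\nabla v\ra,\\
\dv(\sigma\nabla v)&=\sigma^2+\la\nabla\sigma,\nabla v\ra .
\end{align*}
Hence
$$\dv\bigl((N+\sigma g-A)\nabla v\bigr)=|N|^2+q+\Ric(\nabla v,\nabla v).$$
We have $|A|\le\sigma$ and $\Ric\ge2\eps\sigma g$. Multiplying by $\phi^2$ and integrating by parts, we obtain
$$\int\phi^2\bigl(|N|^2+q+2\eps\sigma|\nabla v|^2\bigr)\le2\int\phi|\nabla\phi||\nabla v|\,(|N|+2\sigma).$$
The Schwarz inequality gives \eqref{e:cacc}.

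Let $\psi$ be $1$ on $[0,\eta]$, $0$ on $[2\eta,\infty)$ and linear in between. Integrating $\dv(\phi\,\psi(|\nabla v|)\nabla v)$ gives
$$\int\phi\,\psi(|\nabla v|)\,\sigma\le2\eta\int|\nabla\phi|+2\int_{\{\eta<|\nabla v|<2\eta\}}\phi|H| .$$
Now \eqref{e:mass} follows from $|H|\le|N|+\sigma$.
\end{proof}

The next lemma is what allows the endpoint $q\ge0$, where \eqref{e:cacc} gives no control of $\sigma^2$. Put $m(x,r)=r^2\avg_{B(x,r)}\sigma$.

\begin{lem}\label{lem:energy}
Assume \eqref{e:pinch} and $q\ge0$. There is $C=C(n,\eps)$ such that $m(x,r)\le C$ for all $x$ and $r$. Moreover, on each ball $B(x,2r)$ there is a solution of $\Delta v=\sigma$ with
$$\avg_{B(x,2r)}\E(v)\le Cr^{-4}\,m(x,8r).$$
\end{lem}

\begin{proof}
Scale so that $r=1$, and write $B_t=B(x,t)$ and $m=m(x,8)$. We may assume $m>0$. Let $v\in H_0^1(B_8)$ solve $\Delta v=\sigma$. We first show that
\begin{equation}\label{e:mm}
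\avg_{B_2}\E(v)\le C(m+m^2).
\end{equation}
The function $f=m-v$ is positive and superharmonic, so $\avg_{B_4}|\nabla\log f|^2\le C$. By (c), $\avg_{B_4}f\le Cm$. Put $u=|\nabla v|^2$. H\"older's inequality gives
$$\avg_{B_4}u^{1/3}\le\Bigl(\avg_{B_4}|\nabla\log f|^2\Bigr)^{1/3}\Bigl(\avg_{B_4}f\Bigr)^{2/3}\le Cm^{2/3}.$$
Let $0\le\chi\le1$ be $1$ on $B_3$ and supported in $B_4$, with $|\nabla\chi|\le2$. Put $K=2n+1$ and $\phi=\chi^K$. Note that
$$|\nabla u|\le2|\nabla v|(|N|+\sigma)\le u+\sigma+\E(v).$$
Let $P=(\avg_{B_4}(\phi^2u)^{\frac n{n-1}})^{\frac{n-1}n}$. By (a), \eqref{e:cacc} and H\"older's inequality,
$$P\le C\avg_{B_4}\chi^{2K-2}u+Cm\le CP^{1-\frac1K}\Bigl(\avg_{B_4}u^{1/3}\Bigr)^{\frac3K}+Cm .$$
The exponents match because $(1-\frac1K)\frac{n-1}n+\frac3K=1$. Hence $P\le C(m+m^2)$, and \eqref{e:mm} follows from \eqref{e:cacc}.

Suppose $m\ge1$, and let $I$ be a positive integer. The sets $\{\eta<|\nabla v|<2\eta\}$, for $\eta=2^{-j}m$ and $I\le j<2I$, are disjoint. By \eqref{e:mm}, the integral of $|N|$ over the part of one of them in $B_2$ is at most $Cm\operatorname{Vol}(B_2)/I$. We use this $\eta$ in \eqref{e:mass}, with a cutoff between $B_1$ and $B_2$, and bound the last term by $3\eta^{-2}\int_{B_2}\E(v)$. This gives $m(x,1)\le Cm/I+C\,16^I$. If $m<1$, then $m(x,1)\le C$. After rescaling, we have in both cases
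\begin{equation}\label{e:absorb}
m(x,r)\le\frac CI\,m(x,8r)+C\,16^I .
\end{equation}

We finish with the absorption argument of Simon \cite{Si}. Fix $p$ and $R$. Call $B(x,r)$ admissible if $2r\le R-d(p,x)$, and let $\Theta<\infty$ be the supremum of $m(x,r)$ over admissible balls. An admissible $B(x,r)$ is covered by $C(n)$ balls $B(y,r/16)$ with $y\in B(x,r)$, and each $B(y,r/2)$ is admissible. So \eqref{e:absorb} gives $\Theta\le C\Theta/I+C\,16^I$. Taking $I$ large, we get $\Theta\le C(n,\eps)$. Since $p$ and $R$ are arbitrary, $m(x,r)\le C$ always. The second assertion now follows from \eqref{e:mm}.
\end{proof}

We write $\Hess^\circ v$ for the trace-free Hessian and put $c=\sqrt{(n-1)/n}$. The algebra behind the refined Kato inequality is that a trace-free symmetric form $T$ has operator norm at most $c|T|$.

\begin{lem}\label{lem:weighted}
Let $n\ge4$ and $0\le a<1$. Let $G$ be a smooth positive superharmonic function on an open set $\Omega\subset M$. Then every $v\in C_c^\infty(\Omega)$ satisfies
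$$\int G^{-a}|\Hess^\circ v|^2\le c^2\tau_a^2\int G^{-a}(\Delta v)^2,\qquad \tau_a=\frac{n+(n-2)a}{n-(n-2)a}.$$
\end{lem}

\begin{proof}
Let $w=G^{-a}$ and $Z=-\nabla\log G$. Then $\nabla w=awZ$ and $\dv(wZ)\ge(1+a)w|Z|^2$. Thus, for compactly supported Lipschitz $f$,
\begin{equation}\label{e:wp}
(1+a)\int w|Z|^2f^2\le-\int w\la Z,\nabla f^2\ra .
\end{equation}
This is the weighted Poincar\'e inequality $\frac{(1+a)^2}4\int w|Z|^2f^2\le\int w|\nabla f|^2$ before the Schwarz inequality is applied. For $a=0$ the weight is the one used in \cite{LW}. Put
\begin{gather*}
D^2=\int w(\Delta v)^2,\qquad T^2=\int w|\Hess^\circ v|^2,\qquad X^2=\int w|Z|^2|\nabla v|^2,\\
P=\int w\,\Delta v\,\la Z,\nabla v\ra,\qquad Q=-\int w\,\Hess^\circ v(\nabla v,Z).
\end{gather*}
Then $|P|\le DX$ and $Q\le cTX$. Inequality \eqref{e:wp} with $f=|\nabla v|$ reads
$$(1+a)X^2\le2Q-\tfrac2nP .$$
The Bochner formula says that
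$$\dv\bigl(\Hess v(\nabla v)-\Delta v\,\nabla v\bigr)=|\Hess^\circ v|^2-c^2(\Delta v)^2+\Ric(\nabla v,\nabla v).$$
Integrating it against $w$ gives
$$T^2-c^2D^2\le a\,(Q+c^2P).$$
We may assume $D,X>0$ and $T=c\tau D$ with $\tau>1$. Write $P=tDX$, where $|t|\le1$, and put $b=\frac{2a}{1+a}$. The two inequalities combine to give
$$\tau^2-1\le\frac bn(\tau+t)\bigl((n-1)\tau-t\bigr)\le\frac bn(\tau+1)\bigl((n-1)\tau-1\bigr),$$
since the middle expression is nondecreasing in $t\in[-1,1]$. Therefore $\tau\le\frac{n-b}{n-(n-1)b}=\tau_a$.
\end{proof}

\section*{Vanishing theorems for the Ricci curvature}

In both proofs we suppose that $S(p)>0$ at some point $p$, and we write $B_R=B(p,R)$.

\begin{proof}[Proof of Theorem \ref{thm:quartic}]
Choose a small closed ball $D$ about $p$ on which $\sigma>0$, and a nonzero $\chi\ge0$ in $C_c^\infty(\operatorname{int}D)$. Any solution of $\Delta v=\sigma$ on $D$ satisfies $\int\chi\sigma=-\int\la\nabla\chi,\nabla v\ra$. Hence $\int_D\E(v)\ge c_0$ for a constant $c_0>0$ independent of $v$. Let $v_R$ be given by Lemma \ref{lem:energy} on $B_{2R}$. For large $R$,
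\begin{equation}\label{e:lower}
c_0\le\int_{B_{2R}}\E(v_R)\le C\,\frac{V(R)}{R^4}\,m(p,8R)\le C\,\frac{V(R)}{R^4}.
\end{equation}
In particular $V(R)\ge c_1R^4$ for all large $R$, with $c_1>0$.

Choose $R_j\to\infty$ with $V(R_j)\le CR_j^4$. By \eqref{e:lower}, the tensors $\Hess v_{R_j}$ are locally bounded in $L^2$, and $\nabla v_{R_j}$ is bounded in $L^2(D)$. We subtract constants and apply the Poincar\'e inequality and elliptic estimates. A subsequence then converges smoothly on compact sets to a solution of $\Delta v=\sigma$ on $M$ with $\int_M\E(v)<\infty$.

Let $t(r)=\int_{M\setminus B_r}\E(v)$ and $\delta>0$. Apply \eqref{e:mass} to $v$, with $\eta=\delta/R$ and a cutoff between $B_R$ and $B_{2R}$. This gives
$$\int_{B_R}\sigma\le C\delta\,\frac{V(R)}{R^2}+C\sqrt{V(R)\,t(r)}+\frac{3R^2}{\delta^2}\,t(r)+\int_{B_r}(2|N|+3\sigma).$$
Multiply by $R^2/V(R)$ and use $V(R)\ge c_1R^4$. We find
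$$\limsup_{R\to\infty}m(p,R)\le C\bigl(\delta+\sqrt{t(r)}+\delta^{-2}t(r)\bigr).$$
Letting $r\to\infty$ and then $\delta\to0$ shows that $m(p,R)\to0$. This contradicts \eqref{e:lower} along $R_j$. Hence $S\equiv0$, and so $\Ric\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Let $E=\Ric-\frac Sng$. The assumption means that $|E|\le\theta S/\sqrt{n(n-1)}$ for some $\theta<1$. It gives \eqref{e:pinch} with $\eps=\frac{1-\theta}n$. It also gives $q\ge(\frac n{4(n-1)}-\kappa)S^2$, where the coefficient is positive. By Lemma \ref{lem:energy},
\begin{equation}\label{e:L2}
\int_{B_R}S^2\le CR^{-4}V(R).
\end{equation}
Since $\tau_a=\frac{n-2}2$ at $a=\frac{n-4}{n-2}$, we can fix $a\in(\frac{n-4}{n-2},1)$ with $\Lambda=\frac{2\theta\tau_a}{n-2}<1$.

Fix a nonzero $\chi\ge0$ in $C_c^\infty(B_1)$. For $R\ge4$, let $G_R\in H_0^1(B_{4R})$ solve $\Delta G_R=-\chi$, and put
$$\gamma_R=R^2/V(R),\qquad G=\gamma_R+G_R .$$
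By (c), $\int_{B_{4R}}G_R\le CR^2$. By (b), $G\le C\gamma_R$ on $B_R\setminus B_{R/2}$. By the maximum principle, $G\ge G_4$, which has a positive minimum on $\overline{B_1}$. Constants here do not depend on $R$.

Let $\|\cdot\|$ be the norm of $L^2(B_R,G^a\,dV)$. For $v\in C_c^\infty(B_R)$, the identity $\dv E=\frac{n-2}{2n}dS$ and Lemma \ref{lem:weighted} give
$$\Bigl|\int S\Delta v\Bigr|=\frac{2n}{n-2}\Bigl|\int\la E,\Hess^\circ v\ra\Bigr|\le\frac{2\theta}{(n-2)c}\int S|\Hess^\circ v|\le\Lambda\|S\|\,\|G^{-a}\Delta v\|.$$
The orthogonal complement of the functions $G^{-a}\Delta v$ consists of harmonic functions. So the projection $h$ of $S$ to this complement is harmonic, and
$$\|h\|^2=\int_{B_R}Sh\,G^a\ge(1-\Lambda^2)\|S\|^2 .$$
For a large constant $K$, the set $\Sigma=B_R\cap\{G>K\gamma_R\}$ lies in $B_{R/2}$. We have
$$\sup_{B_{R/2}}h^2\le\frac{C\|h\|^2}{\gamma_R^aV(R)},\qquad \int_\Sigma G^a\le(K\gamma_R)^{a-1}\int_{B_R}G\le CK^{a-1}\gamma_R^aV(R).$$
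Splitting the integral of $ShG^a$ between $\Sigma$ and its complement, we obtain
$$\sqrt{1-\Lambda^2}\,\|S\|\le\|h\|\le CK^{\frac{a-1}2}\|S\|+(K\gamma_R)^{\frac a2}\Bigl(\int_{B_R}S^2\Bigr)^{\frac12}.$$
Fix $K$ so large that the first term on the right can be absorbed. Then \eqref{e:L2} gives
$$\int_{B_1}S^2\le C\|S\|^2\le CV(R)^{1-a}R^{2a-4}\le CR^{\,n-4-(n-2)a}.$$
The right side tends to $0$ as $R\to\infty$, which contradicts $S(p)>0$.

For the last assertion, we may assume $\eps\le\frac1n$. Then \eqref{e:pinch} implies
$$|\Ric|^2\le\bigl((1-(n-1)\eps)^2+(n-1)\eps^2\bigr)S^2.$$
The coefficient decreases in $\eps$, and it equals $\frac1{n-1}$ at $\eps=\frac{n-2}{n(n-1)}$.
\end{proof}

\section*{Result of noncompact pinched manifolds}

Put $k=n-2\ge2$, and fix $\delta>0$ with $\frac{1-k\delta}{2(n-1)}\ge\eps$. Let $\Gamma$ be the set of symmetric forms $B$ with $B+\delta(\tr B)g>0$. We say that $B$ has \emph{margin} $b>0$ if $B+\delta(\tr B)g\ge bg$. The set $\Gamma$ is an open convex cone. It depends only on the conformal class, and it contains every nonzero nonnegative form. If $A\in\Gamma$, then $\Ric>\eps Sg>0$.

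We regard forms on $\mathbb R^2$ as forms on $\mathbb R^n$ by extending them by zero. This changes the margin only by a factor depending on $\delta$. Recall also that
\begin{equation}\label{e:conf}
A(e^{2\psi}g)=A(g)+k\bigl(-\Hess\psi+d\psi^2-\tfrac12|\nabla\psi|^2g\bigr).
\end{equation}

The first lemma is a variant of the deformations of Aubin \cite{Au} and Ehrlich \cite{Eh}.

\begin{lem}\label{lem:strict}
Let $M$ be connected and noncompact. Suppose that $A\in\overline\Gamma$ everywhere, and that $A\in\Gamma$ outside a compact set $K$. Then a compactly supported conformal change makes $A\in\Gamma$ everywhere.
\end{lem}

\begin{proof}
Take a Morse function, and push its critical points in $K$ out of $K$ along disjoint arcs that avoid the other critical points. This gives a function $f$ with $df\ne0$ on $K$. For large $b$, the form $\Hess e^{bf}=b^2e^{bf}(df^2+b^{-1}\Hess f)$ lies in $\Gamma$ on a compact neighborhood $K'$ of $K$. Let $P\in C_c^\infty(M)$ equal $e^{bf}$ near $K'$. By \eqref{e:conf}, for small $t>0$ the metric $e^{-2tP}g$ has $A\in\overline\Gamma+\Gamma\subset\Gamma$ on $K'$. On the rest of the support of $P$ the same holds because $\Gamma$ is open.
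\end{proof}

Our manifold will be a $k$-torus bundle over a punctured plane, with a Ricci-flat piece inserted at each puncture. The next lemma solves the problem to leading order on the plane.

Write $\zeta=x_1+\ii x_2$ and $\partial=\partial/\partial\zeta$, and let $I$ be the Euclidean metric. Fix, in this order:
\begin{itemize}
\item $\vartheta\in(0,\frac12)$ with $\vartheta^2<\delta(1-\vartheta^2)$, and $\mu\in(\frac1{1+\delta},1)$;
\item an integer $D$ with $\delta(Dt^2-2)>1+t^2$ for all $t\ge\vartheta/2$;
\item an even integer $L>D$, and $J=kL$.
\end{itemize}
Let $\zeta_j=e^{2\pi\ii j/J}$, $r_j=|\zeta-\zeta_j|$ and $r=\min_jr_j$. For $i\in\mathbb Z/k$ put
\begin{gather*}
h_i=\sum_{j\equiv i\ (\mathrm{mod}\ k)}\log r_j=\log\bigl|\zeta^L-e^{2\pi\ii i/k}\bigr|,\qquad h=\sum_ih_i=\log|\zeta^J-1|,\\
w_i=h_i-h_{i-1},\qquad T=\sum_i\bigl(dw_i^2-\tfrac12|\nabla w_i|^2I\bigr),\qquad \omega=r^{\mu-2}(1+r)^{-D-\mu}.
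\end{gather*}
We write $f=O_2(F)$ if $r^l|\nabla^lf|\le CF$ for $l=0,1,2$.

\begin{lem}\label{lem:plane}
There are constants $\eta,b_0>0$ and a smooth function $u$ on $\{r>0\}$, invariant under $\zeta\mapsto\zeta_1\zeta$, with the following properties.
\begin{enumerate}
\item[(i)] The form $\B=-\Hess u-T$ has margin $b_0\omega$.
\item[(ii)] $u=O_2(r^{-D})$ at infinity.
\item[(iii)] The function $\psi=(u-h)/k$ satisfies $\psi=\psi(\zeta_j)-\eta r^\mu+O_2(r|\log r|)$ near $\zeta_j$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $T=2\operatorname{Re}(Q\,d\zeta^2)$ with $Q=\sum(\partial w_i)^2$. Also $\Hess f=2\operatorname{Re}(\partial^2f\,d\zeta^2)$ for harmonic $f$. The rotation $\zeta\mapsto\zeta_1\zeta$ permutes the $w_i$ cyclically, so $\zeta^2Q$ is a rational function of $\zeta^J$. It vanishes at $0$ and $\infty$. The only poles of $Q$ are the $\zeta_j$, with leading term $\frac12(\zeta-\zeta_j)^{-2}$. Hence $Q=\frac{J^2}2\zeta^{J-2}(\zeta^J-1)^{-2}$, and
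\begin{equation}\label{e:force}
\partial^2h+Q=-\frac J2\,\frac{\zeta^{J-2}}{\zeta^J-1}=-\sum_{j=1}^{J/2}\frac1{\zeta^2-\zeta_j^2}.
\end{equation}

Let $\Phi_0=-\int_{-1}^1\log|\zeta-t|\,dt$. Off the segment $[-1,1]$ it is harmonic, with $\partial^2\Phi_0=(\zeta^2-1)^{-1}$. The function $\Phi_0+\pi|x_2|$ is harmonic across the open segment. We smooth the corner inside the lens
$$\Omega=\{|x_2|<b(x_1)\},\qquad b=\vartheta(1-x_1^2).$$
Let $\xi$ be a smooth even function with $\xi(t)=|t|$ for $|t|\ge1$, such that $\xi''$ is positive on $(-1,1)$ and nonincreasing in $|t|$. On $\Omega$ put $t=x_2/b$ and $\Theta=b\,\xi(t)$. Then
$$\Hess\Theta=\frac{\xi''}b\,(dx_2-tb'\,dx_1)^2-2\vartheta\,(\xi-t\xi')\,dx_1^2 .$$
Here $0\le\xi-t\xi'=\int_{|t|}^1s\,\xi''(s)\,ds\le\frac12\xi''(t)$. So the least eigenvalue of $\Hess\Theta$ is at least $-\vartheta\xi''$, and its trace is at least $(\vartheta^{-1}-\vartheta)\xi''$. By the choice of $\vartheta$, we have $\Hess\Theta\in\Gamma$ on $\Omega$.

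Let $\Phi=\Phi_0+\pi(|x_2|-\Theta)$ on $\Omega$ and $\Phi=\Phi_0$ elsewhere. This function is even and is smooth except at $\pm1$. Near those points $\Phi=\Phi(1)+O_2(r|\log r|)$, because $b$ is comparable to $r$ in $\Omega$ there. Put
$$u_1=h+\sum_{j=1}^{J/2}\Phi(\zeta/\zeta_j).$$
By \eqref{e:force}, $-\Hess u_1-T$ is the sum of $J/2$ rotated copies of $\pi\Hess\Theta$, each extended by zero outside its lens. So it lies in $\overline\Gamma$ everywhere, and in $\Gamma$ on the disc $\{|\zeta|\le\vartheta/2\}\subset\Omega$. For $|\zeta|>1$ the function $u_1$ is harmonic and invariant under $\zeta\mapsto\zeta_1\zeta$, and it tends to $0$ at infinity. Hence $u_1=O_2(r^{-J})$ at infinity.

It remains to create the margin. Let $F=(1+|\zeta|^2)^{-D/2}$. In polar frames about $\zeta_j$ and $0$ respectively,
\begin{align*}
\Hess r_j^\mu&=\mu r_j^{\mu-2}\operatorname{diag}(\mu-1,\,1),\\
\Hess F&=D(1+|\zeta|^2)^{-\frac D2-2}\operatorname{diag}\bigl((D+1)|\zeta|^2-1,\,-1-|\zeta|^2\bigr).
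\end{align*}
The first form has margin comparable to $r_j^{\mu-2}$. The second has margin comparable to $|\zeta|^{-D-2}$ for $|\zeta|\ge\vartheta/2$. Let $\chi$ be a cutoff equal to $1$ near $0$, with small support. For a large constant $C_1$, the Hessian of $F_1=\sum_j\chi(r_j)r_j^\mu+C_1F$ has margin comparable to $\omega$ on $\{|\zeta|\ge\vartheta/2\}$. Then $u=u_1-k\eta F_1$ has all the stated properties if $\eta>0$ is small.
\end{proof}

The inserted pieces are the Riemannian forms of the metrics in \cite{My,KN}; see also \cite{KRWY}. We need their dependence on the parameter.

\begin{lem}\label{lem:core}
For $0<\alpha<\frac12$ there is a connected Ricci-flat four-manifold $(X_\alpha,g_\alpha)$ with a proper continuous function $\rho\ge0$ such that, on $\{\rho>0\}=(0,\infty)\times T^3$,
$$g_\alpha=e^{2U}\Pi^2d\theta^2+e^{2\nu-2U}(d\rho^2+dz^2)+e^{-2U}\rho^2d\varphi^2 .$$
Here $\theta,z\in\mathbb R/\mathbb Z$ and $\varphi\in\mathbb R/2\pi\mathbb Z$, and the constant $\Pi$ satisfies $\log\Pi=\log\alpha+O(1)$. The functions $U,\nu$ depend on $(\rho,z)$, and for $\rho\ge1$
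$$U=\alpha\log\rho+U_\infty+O(e^{-\rho}),\qquad \nu=\alpha^2\log\rho+\nu_\infty+O(e^{-\rho}),$$
with constants $U_\infty,\nu_\infty=O(\alpha)$. The errors are uniform in $\alpha$, and their first two derivatives obey the same bound.
\end{lem}

\begin{proof}
Let $U_0=-\frac12\int_{-\alpha/2}^{\alpha/2}(\rho^2+(z-t)^2)^{-1/2}dt$ be the Schwarzschild potential of mass $\alpha/2$. Put
$$U=U_0+W,\qquad W=\sum_{j\ne0}\Bigl(U_0(\rho,z-j)+\frac\alpha{2|j|}\Bigr),$$
and define $\nu$ by $\nu_\rho=\rho(U_\rho^2-U_z^2)$, $\nu_z=2\rho U_\rho U_z$ and $\nu(0,\frac12)=0$. By \cite{KN}, the metric is Ricci-flat and periodic in $z$. The $\varphi$-circle closes up smoothly over $\rho=0$, $\frac\alpha2<|z|\le\frac12$.

Near the remaining segment, the metric is the Schwarzschild metric distorted by the smooth even harmonic function $W$. Its horizon is regular, with surface gravity $e^{2W(0,\alpha/2)}/(2\alpha)$; see \cite{GH}. So the $\theta$-circle closes up smoothly when $\Pi=4\pi\alpha e^{-2W(0,\alpha/2)}$. The series shows that $W(0,\alpha/2)=O(\alpha)$.

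The Fourier expansion of $U$ in $z$ is
$$U=\alpha\log\frac\rho2+\alpha\gamma_E-\sum_{l\ge1}\frac{2\sin\pi l\alpha}{\pi l}\,K_0(2\pi l\rho)\cos2\pi lz,$$
where $\gamma_E$ is Euler's constant and $K_0$ is the Bessel function. This gives the expansion of $U$. It also shows that $\nu_\rho-\alpha^2/\rho$ and $\nu_z$ are $O(\alpha^2e^{-\rho})$ for $\rho\ge1$, as are their derivatives. On the line $z=\frac12$ we have $U_z=0$, and $|U_\rho|\le C\alpha$ for $\rho\le1$. Hence $\nu(1,\frac12)=O(\alpha^2)$, and the expansion of $\nu$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
We take $\alpha$ small and put $\ah=\alpha\log\frac1\alpha$. Constants may depend on $n$, $\delta$ and the data of Lemma \ref{lem:plane}, but not on $\alpha$. Indices of circles are taken modulo $k$.

For $f=(\gamma,y_1,\dots,y_k)$ on a planar domain and a constant $\ell>0$, let
$$g(f)=e^{2\gamma}|d\zeta|^2+\ell^2\sum_ie^{2y_i}d\theta_i^2,\qquad\theta_i\in\mathbb R/\mathbb Z,\qquad Y=\sum_iy_i .$$
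In the natural orthonormal frame, $e^{2\gamma}\Ric$ is block diagonal. In terms of Euclidean derivatives, its base block is
$$-\Delta\gamma\,I-\Hess Y+d\gamma\otimes dY+dY\otimes d\gamma-\la\nabla\gamma,\nabla Y\ra I-\sum_idy_i^2,$$
and its fibre block is diagonal with entries $-\Delta y_i-\la\nabla Y,\nabla y_i\ra$. Therefore
\begin{equation}\label{e:structure}
e^{2\gamma}A=\Lin(\nabla^2f)+\Q_1(\nabla f,\nabla Y)+\Q_2(\nabla y,\nabla y).
\end{equation}
Here $\Lin$ is linear, $\Q_1$ and $\Q_2$ are bilinear, and all three have constant coefficients. The term $\Q_2$ is the contribution of $-\sum dy_i^2$.

\smallskip\noindent\emph{Step 1: the ends of the inserted pieces.}
Near $\zeta_j$ write $\zeta-\zeta_j=e^{s+\ii\varphi}$. Let $w^j$ be the vector with entry $s$ in place $j$, entry $-s$ in place $j+1$, and zeros elsewhere. Then $\hat w=w-w^j$ is smooth at $\zeta_j$. By symmetry, the numbers
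$$c_0=(\hat w_j-\hat w_{j+1})(\zeta_j),\qquad c_1=(h_{j-1}-h_j+s)(\zeta_j)$$
do not depend on $j$.

Dropping the exponential errors in Lemma \ref{lem:core} leaves a Kasner metric, which is Ricci-flat. Given $\rho_*\ge1$, put
$$\beta=\alpha^2e^{-\nu_\infty}\rho_*^{-\alpha^2},\qquad\lambda=\beta/\alpha,$$
and relate $\rho$ to $s$ by $t=\log(\rho/\rho_*)=\alpha^{-2}\log(1+\beta s)$. Then $ds=e^{\nu_\infty}\rho^{\alpha^2-1}d\rho$, and the Kasner metric is a constant multiple of
\begin{equation}\label{e:kasner}
e^{2(1-\alpha)t}(ds^2+d\varphi^2)+\ell_1^2e^{2\alpha t}d\theta^2+\ell_2^2e^{2(\alpha^2-\alpha)t}dz^2,
\end{equation}
where $\ell_1=\Pi e^{2U_\infty}\rho_*^{2\alpha-1}$ and $\ell_2=e^{\nu_\infty}\rho_*^{\alpha^2-1}$. We choose $\rho_*$ so that
\begin{equation}\label{e:match}
\log(\ell_1/\ell_2)=\lambda c_0+\beta c_1 .
\end{equation}
The left side is $\log\alpha+O(1)+(2\alpha-\alpha^2)\log\rho_*$, and the right side is $O(\alpha)$ uniformly in $\rho_*\ge1$. So a solution exists by the intermediate value theorem, and it satisfies $(2\alpha-\alpha^2)\log\rho_*=\log\frac1\alpha+O(1)$. Consequently
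$$\beta=\alpha^2(1+O(\ah)),\qquad\lambda^2=\beta(1+O(\ah)),\qquad\kappa_0:=\frac{(1-\alpha)\beta}{\alpha^2}-1=O(\ah).$$

Near $\zeta_j$ define $f^K$ and $f^M$ by the following table, with all other entries zero.
$$\begin{array}{c|ccc}
&\gamma&y_j&y_{j+1}\\\hline
f^K&(1-\alpha)t-s&\alpha t&(\alpha^2-\alpha)t\\
f^M&\kappa_0s-\frac\beta2s^2&\lambda s&(\beta-\lambda)s
\end{array}$$
By \eqref{e:kasner}, $g(f^K)$ is Ricci-flat. By Taylor's formula, $R_j=f^K-f^M$ is $O(\beta\ah)$ in $C^2$ on any fixed annulus about $\zeta_j$. Put $r_0=\alpha^{2/(1-\mu)}$, and fix a small $r_1>0$ independent of $\alpha$. For $r_0/2\le r\le r_1$ we have $|s|\le C\log\frac1\alpha$, and so
\begin{equation}\label{e:fK}
|\nabla f^K|\le C\ah/r,\qquad|\nabla Y^K|\le C\beta/r,\qquad\nabla y^K=\lambda\nabla w^j+O(\beta/r).
\end{equation}

\smallskip\noindent\emph{Step 2: the metric over the plane.}
Define $f^0$ by
$$\gamma^0=\Bigl(\kappa_0+\frac{\beta c_0}2\Bigr)h-\frac\beta4\sum_iw_i^2+\beta\psi,\qquad y_i^0=\lambda w_i+\beta(h_{i-1}+\psi).$$
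Note that $Y^0=\beta u$. We claim that
\begin{equation}\label{e:lead}
\Lin(\nabla^2f^0)+\beta\Q_2(\nabla w,\nabla w)=\beta\B,\qquad\Lin(\nabla^2f^M)+\beta\Q_2(\nabla w^j,\nabla w^j)=0 .
\end{equation}
Indeed, $h_i$ is harmonic and $\Delta w_i^2=2|\nabla w_i|^2$. So the terms of the Ricci tensor that enter the first identity add up to $\beta(\B-\Delta\psi\,I_n)$. Since $\tr\B=-k\Delta\psi$, their trace is $-2(n-1)\beta\Delta\psi$. Passing from $\Ric$ to $A$ therefore leaves $\beta\B$. The second identity is the same computation with $(h,w,\psi)$ replaced by $(s,w^j,0)$, because $\partial^2s+2(\partial s)^2=0$.

Let $\chi$ be $1$ on $[0,r_1]$ and $0$ on $[2r_1,\infty)$. On $\{r\ge r_0/2\}$ put
$$f=f^0+\sum_j\chi(r_j)R_j .$$
For $r_j\le r_1$ we have $f=f^K+P$ with $P=f^0-f^M$. Explicitly,
$$P_\gamma=\Bigl(\kappa_0+\frac{\beta c_0}2\Bigr)(h-s)-\frac\beta2s\,(\hat w_j-\hat w_{j+1}-c_0)-\frac\beta4\sum_i\hat w_i^2+\beta\psi .$$
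Each $P_{y_i}$ is $\lambda\hat w_i+\beta\psi$ plus $\beta$ times a fixed smooth function. Thus $P$ is continuous at $\zeta_j$. For $r_0/2\le r\le r_1$, Lemma \ref{lem:plane}(iii) gives
\begin{gather}
P=P(\zeta_j)-\beta\eta r^\mu(1,\dots,1)+O_2(\ah r),\label{e:P1}\\
\nabla P_y=\lambda\nabla\hat w+O(\beta r^{\mu-1}),\qquad\nabla P_Y=O(\beta r^{\mu-1}).\label{e:P2}
\end{gather}

Also $(P_{y_j}-P_{y_{j+1}})(\zeta_j)=\lambda c_0+\beta c_1$. Choose $\ell$ so that $\ell\exp((P_{y_j}-P_\gamma)(\zeta_j))=\ell_1$. By symmetry this does not depend on $j$. By \eqref{e:match}, the metric
$$g^K=g\bigl(f^K+P(\zeta_j)\bigr)$$
is then a constant multiple of the product of \eqref{e:kasner} with a flat torus $T^{k-2}$, where $\theta=\theta_j$ and $z=\theta_{j+1}$.

\smallskip\noindent\emph{Step 3: its curvature.}
We show that
\begin{equation}\label{e:main}
e^{2\gamma}A(g(f))=\beta\B+O(\beta\ah\,\omega)\qquad\text{on }\{r\ge r_0\}.
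\end{equation}
First let $r\ge r_1$. At infinity, $w_i$ and $h_i-h/k$ are $O_2(r^{-L})$. Together with Lemma \ref{lem:plane}(ii), this gives
$$|\nabla f|\le C\ah r^{-1},\qquad|\nabla w|\le Cr^{-D-1},\qquad|\nabla Y|+|\nabla y-\lambda\nabla w|\le C\beta r^{-D-1}.$$
The terms $\chi(r_j)R_j$ are $O(\beta\ah)$ in $C^2$ and vanish for $r\ge2r_1$. So \eqref{e:main} follows from \eqref{e:structure}, \eqref{e:lead} and $\lambda^2=\beta(1+O(\ah))$.

Now let $r_0\le r\le r_1$. From \eqref{e:structure} for $f$ we subtract the same formula for $f^K$, whose value is zero. By \eqref{e:lead},
$$\Lin(\nabla^2P)=\beta\B-\beta\mathcal D,\qquad\mathcal D=\Q_2(\nabla w,\nabla w)-\Q_2(\nabla w^j,\nabla w^j)=O(1/r).$$
By \eqref{e:fK}, \eqref{e:P1} and \eqref{e:P2}, the difference of the $\Q_1$ terms is at most
$$C\bigl(|\nabla f^K||\nabla P_Y|+|\nabla P||\nabla Y^K|+|\nabla P||\nabla P_Y|\bigr)\le C\beta\ah\,r^{\mu-2}.$$
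The difference of the $\Q_2$ terms is $\lambda^2\mathcal D+O(\alpha\beta r^{\mu-2})$. Since $(\lambda^2-\beta)\mathcal D=O(\beta\ah/r)$, this proves \eqref{e:main}. By Lemma \ref{lem:plane}(i), $A(g(f))\in\Gamma$ on $\{r\ge r_0\}$ when $\alpha$ is small.

\smallskip\noindent\emph{Step 4: gluing.}
Let $M$ be the union of $\{r\ge r_0/2\}\times T^k$ with $J$ compact pieces $\{\rho\le\mathrm{const}\}\times T^{k-2}\subset X_\alpha\times T^{k-2}$. The $j$th piece is attached along $r_j=r_0/2$ by the coordinates above. Let $g_c$ be the Ricci-flat product metric on $X_\alpha\times T^{k-2}$, scaled so that its Kasner approximation is $g^K$.

Consider the annulus $r_0/2\le r_j\le2r_0$. There $e^{\gamma}=1+o(1)$, and we measure tensors and their derivatives with $g^K$. We have $\rho\ge\rho_*\alpha^C\ge\alpha^{-1/(3\alpha)}$. Differentiating along a vector of length $r$ costs a factor of at most $C\rho$ in the estimates of Lemma \ref{lem:core}. Hence $g_c-g^K=O_2(\rho^2e^{-\rho})$, which is smaller than any power of $\alpha$. Since $r_0^{1-\mu}=\alpha^2$, formula \eqref{e:P1} shows that
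$$e^{2\beta\eta r^\mu}g(f)-g^K=O_2(\beta\ah r^\mu).$$
Using a cutoff in $r/r_0$, we interpolate to obtain a metric $\hat g$. It equals $g_c$ on the inserted piece and for $r\le r_0$, and it equals $e^{2\beta\eta r^\mu}g(f)$ near $r=2r_0$. Then $A(\hat g)=0$ for $r\le r_0$, and $A(\hat g)=O(\beta\ah r^{\mu-2})$ for $r_0\le r\le2r_0$.

Let $\chi_1(r)$ be smooth and nondecreasing, equal to $0$ for $r\le r_0/2$ and to $1$ for $r\ge r_0$. Define $F$ by $F'=\mu r^{\mu-1}\chi_1$ and $F=r^\mu$ for $r\ge r_0$, and extend it by a constant over the inserted piece. Set $g=e^{-2\beta\eta F}\hat g$ on the piece and the annulus, and $g=g(f)$ for $r\ge2r_0$. This is a smooth metric on $M$.

On the annulus, \eqref{e:conf} and \eqref{e:fK} give, in the frame above,
$$e^{2\gamma}\bigl(A(g)-A(\hat g)\bigr)=k\beta\eta\Bigl(\frac{F'}r\operatorname{diag}(\mu-1,1)+\mu r^{\mu-1}\chi_1'\,dr^2\Bigr)(1+o(1))+O\Bigl(\beta\ah\,\frac{F'}r\Bigr),$$
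where $1+o(1)$ is a scalar factor. For the term containing $\chi_1'$, we use that $dr^2$ is nonnegative in any frame. The first term in parentheses has margin comparable to $F'/r$. So it absorbs the error, and it also absorbs $A(\hat g)$ on $r_0\le r\le2r_0$, where $F'/r=\mu r^{\mu-2}$. On the inserted piece $g$ is Ricci-flat. Thus $A(g)\in\overline\Gamma$ on all of $M$, and $A(g)\in\Gamma$ outside a compact set.

At infinity, $y_i=O_2(r^{-D})$ and $\gamma=\kappa_1\log|\zeta|+O_2(r^{-D})$ with $\kappa_1=O(\ah)>-1$. So $g$ is asymptotic to the product of a flat two-dimensional cone and a flat torus. It is complete, and it has bounded curvature and quadratic volume growth. Lemma \ref{lem:strict} finishes the proof.
\end{proof}

\begin{rem}
Pinching is also measured by the ratio of the least and greatest Ricci eigenvalues, as in \cite{LN}. If all eigenvalues at a point lie in $[b,(n-1)b]$ with $b\ge0$, then
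$$|\Ric|^2\le nbS-n(n-1)b^2\le\frac n{4(n-1)}S^2 .$$
So Theorem \ref{thm:quartic} applies when the ratio is at least $\frac1{n-1}$. In our examples the ratio is at least $\frac1{n-1}-O(\delta)$. In dimension four the exact constant for this formulation is therefore $\frac13$. The ratio $\frac1{n-1}$ also appears in \cite{GLZ}, as the threshold in a local problem on the sign of the Ricci curvature.
\end{rem}

\end{document}
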